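\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3.4cm, right=3.4cm, top=3cm, bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Transitivity without conjugate points]{Large scale geometry and transitivity of geodesic flows without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37D40. Secondary: 53C22, 20F65.}

\begin{abstract}
We characterize the closed manifolds without conjugate points whose geodesic flow is topologically transitive, in terms of the large scale geometry of the universal cover. It follows that the flow is transitive whenever some asymptotic cone of the fundamental group has a cut point. In dimension three it is transitive if and only if the manifold is not finitely covered by a Seifert manifold. We also prove that geodesic rays diverge in almost every direction, for every closed manifold without conjugate points.
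\end{abstract}

\maketitle

\section{Introduction}

A flow is \textit{transitive} if one of its forward orbits is dense. For the geodesic flow of a closed Riemannian manifold, this means that a single geodesic comes arbitrarily close to every point in every direction. Transitivity holds in negative curvature and fails on flat tori. A classical problem is to decide when it is forced by the topology of the manifold, assuming only that the metric has no conjugate points.

For surfaces of genus at least two, transitivity follows from the work of M. Morse and G. Hedlund \cite{MH} and of L. Green \cite{Gr1}. In higher dimension P. Eberlein \cite{Eb1} proved it when the universal cover satisfies the uniform visibility axiom. This axiom amounts to the hyperbolicity of the fundamental group together with the \textit{divergence of geodesic rays}: two distinct rays issuing from one point must drift infinitely far apart (see \cite{Ru}). Divergence was stated in \cite{Gr2}, but the proof is incomplete beyond dimension two (see \cite{Eb2}), and it appears as a hypothesis in later work such as \cite{CKW}. For fundamental groups that are not hyperbolic, the results we know of rely on convexity. W. Ballmann \cite{Ba1} treated rank one manifolds of nonpositive curvature, and his theorem extends to rank one manifolds without focal points \cite{LZ}.

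In this article we prove transitivity with no assumption of divergence, convexity or hyperbolicity. We replace them by a condition on distances, which only has to hold up to a sublinear error.

Let us fix the setting. Throughout, $M$ is a closed connected smooth Riemannian manifold without conjugate points, with $\dim M\geq 2$. We write $\varphi_t$ for the geodesic flow on the unit tangent bundle $SM$, $X$ for the universal cover, $d$ for its distance and $\Gamma=\pi_1(M)$ for the group of deck transformations. Geodesics have unit speed. Any two points of $X$ are joined by a unique geodesic, and every geodesic of $X$ is minimizing.

The \textit{excess} of two geodesic segments $\alpha,\beta:[0,T]\to X$ is
\[
\ex(\alpha,\beta)=2T+d(\alpha(T),\beta(0))-d(\alpha(0),\beta(T))\geq 0 .
\]
It measures how much longer than necessary is the path that follows $\alpha$, goes straight to $\beta(0)$ and then follows $\beta$.

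\begin{df}\label{dfdefect}
The \emph{concatenation defect} of $M$ at scale $T>0$ is
\[
\kappa(T)=\sup_{\alpha,\beta}\ \inf_{g\in\Gamma}\ \ex(\alpha,g\beta),
\]
where $\alpha$ and $\beta$ range over the geodesic segments of length $T$ in $X$.
\end{df}

We show that there are only two possibilities (Theorem \ref{criterion}). Either $\kappa$ vanishes identically and the geodesic flow is transitive, or $\kappa$ grows linearly and the flow is not transitive. The two cases can thus be told apart in an asymptotic cone. Following C. Dru\c{t}u and M. Sapir \cite{DS}, a finitely generated group is called \textit{wide} if none of its asymptotic cones has a cut point.

\begin{theoalph}\label{thmA}
Let $M$ be a closed manifold without conjugate points, with $\dim M\geq2$. If $\pi_1(M)$ is not wide, then the geodesic flow of $M$ is transitive.
\end{theoalph}

The hypothesis does not involve the metric. It holds for hyperbolic and relatively hyperbolic groups \cite{DS}, for groups with a Morse element \cite{DMS}, and for acylindrically hyperbolic groups \cite{Si}. It also holds for the fundamental group of a closed rank one manifold of nonpositive curvature \cite{KL}. On such a manifold, therefore, \textit{every} metric without conjugate points has a transitive geodesic flow. In nonpositive curvature the hypothesis is also necessary, since in higher rank the flow has nonconstant first integrals (see \cite{Ba2}).

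In dimension three we obtain a complete answer. It includes graph manifolds, whose universal covers never satisfy the uniform visibility axiom.

\begin{theoalph}\label{thmB}
Let $M$ be a closed three-manifold without conjugate points. Its geodesic flow is transitive if and only if no finite cover of $M$ is Seifert fibered.
\end{theoalph}

The same ideas give information on the divergence of rays, with no condition on the fundamental group. For $x\neq y$ in $X$, let $u(x,y)$ be the initial vector of the geodesic from $x$ to $y$. For $v\in SM$, let $\gamma_v$ be any lift to $X$ of the geodesic determined by $v$. Balls $B(x,R)$ are closed.

\begin{theoalph}\label{thmC}
Let $M$ be a closed manifold without conjugate points and let $\mu$ be a $\varphi_t$-invariant probability measure. For $\mu$-almost every $v$ and every $R>0$,
\[
\lim_{t\to\infty}\ \sup_{y\in B(\gamma_v(t),R)}\big|u(\gamma_v(0),y)-\gamma_v'(0)\big|=0 .
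\]
In particular, the distance from $\gamma_v(t)$ to any other geodesic ray issuing from $\gamma_v(0)$ tends to infinity.
\end{theoalph}

Let us indicate where the ingredients come from. The first variation identity in Lemma \ref{lemangle} is classical. Joining two segments by a well chosen group element is familiar for groups with contracting elements, as in the extension lemma of W. Yang \cite{Ya}; here no such element is assumed to exist. Actions on cones with cut points were studied in \cite{DS}. The counting arguments in Proposition \ref{propbranch} and Theorem \ref{thmC} are instances of the mass transport principle (see \cite{BLPS}). The facts on axes used in Section \ref{secthree} go back to \cite{CS} and \cite{IK}.

We do not obtain mixing in Theorem \ref{thmA}, and Theorem \ref{thmC} does not give divergence for every ray. We close with two questions.

\medskip
\noindent\textbf{Question 1.} \textit{Is the geodesic flow topologically mixing whenever $\pi_1(M)$ is not wide?}

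\medskip
\noindent\textbf{Question 2.} \textit{Can a closed manifold without conjugate points have a wide fundamental group and a transitive geodesic flow?}

\subsection*{Organization of the paper}
Section \ref{seccriterion} contains the transitivity criterion. In Section \ref{seccones} we study the action of $\Gamma$ on an asymptotic cone with cut points. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{secA}, \ref{secthree} and \ref{secC}.

\section{A criterion for transitivity}\label{seccriterion}

By Baire's theorem, $\varphi_t$ is transitive if and only if for all nonempty open sets $U,V\subset SM$ there is $t>0$ with $\varphi_t(U)\cap V\neq\emptyset$. A compact piece of orbit is nowhere dense in $SM$, so a dense forward orbit visits every nonempty open set at arbitrarily large times.

\subsection{Lengths and angles}
We begin with two elementary ways of comparing a loss of length with an angle.

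\begin{lem}\label{lemangle}
For every geodesic segment $\gamma:[0,T]\to X$ and every $y\in X$,
\[
T+d(\gamma(T),y)-d(\gamma(0),y)=\frac12\int_0^T\big|\gamma'(s)-u(\gamma(s),y)\big|^2\,ds .
\]
\end{lem}

\begin{proof}
The function $d(\cdot,y)$ is Lipschitz. Since there are no conjugate points, it is smooth away from $y$, with gradient $-u(\cdot,y)$. Hence, except for at most one value of $s$, the derivative of $s+d(\gamma(s),y)$ is
\[
1-\langle\gamma'(s),u(\gamma(s),y)\rangle=\tfrac12|\gamma'(s)-u(\gamma(s),y)|^2 .
\]
Integrating gives the formula.
\end{proof}

\begin{lem}\label{lemcorner}
For every $\delta\in(0,2]$ there is $\eta=\eta(\delta)>0$ with the following property. If $a,x,y\in X$ satisfy $d(a,x)\geq1$, $d(x,y)\geq1$ and $|u(x,a)+u(x,y)|\geq\delta$, then
\[
d(a,y)\leq d(a,x)+d(x,y)-\eta .
\]
\end{lem}

\begin{proof}
Consider the pairs of unit vectors $v,w$ with a common foot point and $|v+w|\geq\delta$. They form a set that is compact modulo $\Gamma$. On this set the continuous $\Gamma$-invariant function $2-d(\exp v,\exp w)$ is positive, because a broken geodesic is not minimizing. Let $\eta$ be its minimum. The lemma follows from the triangle inequality through the points $\exp u(x,a)$ and $\exp u(x,y)$.
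\end{proof}

\subsection{The criterion}
A small excess does not imply that the geodesic from $\alpha(0)$ to $\beta(T)$ stays near $\alpha$ or $\beta$. It does not even control the initial direction of this geodesic. We avoid the difficulty by letting both endpoints move, and averaging.

\begin{thm}[Transitivity criterion]\label{criterion}
The following are equivalent:
\begin{enumerate}
\item the geodesic flow of $M$ is transitive;
\item $\kappa(T)=0$ for every $T>0$;
\item $\liminf_{T\to\infty}\kappa(T)/T=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1), and let $\gamma$ be a lift of a geodesic with dense forward orbit in $SM$. Take segments $\alpha,\beta$ of length $T$ and $\e>0$. There are times $s$ and $t\geq s+T$, and elements $a,b\in\Gamma$, such that $a\alpha(0)$, $a\alpha(T)$, $b\beta(0)$, $b\beta(T)$ are within $\e$ of $\gamma(s)$, $\gamma(s+T)$, $\gamma(t)$, $\gamma(t+T)$ respectively. Since $\gamma$ is minimizing, $\ex(\alpha,a^{-1}b\beta)\leq4\e$. This proves (2), and (2) clearly implies (3).

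Now assume (3), and let $U,V\subset SM$ be nonempty open sets. Let $m$ be the Liouville probability measure. Choose compact sets $K\subset U$ and $K'\subset V$ of positive measure. Choose $\delta>0$ so that every unit vector at distance less than $\delta$ from a vector of $K$ with the same foot point belongs to $U$, and likewise for $K'$ and $V$. By (3) we can fix $T$ such that
\begin{equation}\label{eqT}
4(\kappa(T)+1)<\delta^2\,m(K)\,m(K')\,T .
\end{equation}

Since $m$ is invariant, the mean over $v\in SM$ of the Lebesgue measure of $\{s\in[0,T]:\varphi_s(v)\in K\}$ is $m(K)T$, and similarly for $K'$. Hence there are $v,w\in SM$ for which the sets
\[
I=\{s\in[0,T]:\varphi_s(v)\in K\},\qquad J=\{t\in[0,T]:\varphi_t(w)\in K'\}
\]
satisfy $|I|\geq m(K)T$ and $|J|\geq m(K')T$. By Definition \ref{dfdefect}, the corresponding geodesic segments have lifts $\alpha,\beta:[0,T]\to X$ with
\[
e:=\ex(\alpha,\beta)\leq\kappa(T)+1 .
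\]

\begin{claim}\label{claimexcess}
For all $s,t\in[0,T]$,
\begin{align*}
T+d(\alpha(T),\beta(t))-d(\alpha(0),\beta(t))&\leq e,\\
T+d(\beta(0),\alpha(s))-d(\beta(T),\alpha(s))&\leq e.
\end{align*}
\end{claim}

Indeed, put $D=d(\alpha(T),\beta(0))$, so that $d(\alpha(0),\beta(T))=2T+D-e$. The first inequality follows from
\[
d(\alpha(T),\beta(t))\leq D+t\quad\text{and}\quad d(\alpha(0),\beta(t))\geq 2T+D-e-(T-t).
\]
The second follows from
\[
d(\beta(0),\alpha(s))\leq D+T-s\quad\text{and}\quad d(\beta(T),\alpha(s))\geq 2T+D-e-s.
\]

For almost every $(s,t)\in[0,T]^2$ we have $\alpha(s)\neq\beta(t)$. For these pairs set
\[
P(s,t)=\big|\alpha'(s)-u(\alpha(s),\beta(t))\big|,\qquad Q(s,t)=\big|\beta'(t)+u(\beta(t),\alpha(s))\big| .
\]
Apply Lemma \ref{lemangle} to $\alpha$ with $y=\beta(t)$, and to the reverse of $\beta$ with $y=\alpha(s)$. By Claim \ref{claimexcess},
\[
\int_0^T\!\!\int_0^T (P^2+Q^2)\,ds\,dt\leq4eT .
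\]
So the set where $P\geq\delta$ or $Q\geq\delta$ has area at most $4eT/\delta^2$. By \eqref{eqT} this is less than the area of $I\times J$.

Therefore there is $(s,t)\in I\times J$ with $\alpha(s)\neq\beta(t)$, $P(s,t)<\delta$ and $Q(s,t)<\delta$. The geodesic from $\alpha(s)$ to $\beta(t)$ has initial vector $u(\alpha(s),\beta(t))$, which projects into $U$. Its final vector is $-u(\beta(t),\alpha(s))$, which projects into $V$. This proves (1).
\end{proof}

\section{Asymptotic cones with cut points}\label{seccones}

Fix a point $o\in X$, a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and numbers $T_n\geq1$ with $\lim_\omega T_n=\infty$. The \textit{asymptotic cone} $\cC$ is the set of sequences $(x_n)$ in $X$ with $d(o,x_n)/T_n$ bounded, with the pseudo-distance
\[
d_\omega((x_n),(y_n))=\lim_\omega\frac{d(x_n,y_n)}{T_n},
\]
where sequences at distance zero are identified. It is a geodesic metric space. We also write $o$ for the class of the constant sequence.

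Let $G$ be the group of sequences $g=(g_n)$ in $\Gamma$ with $d(o,g_no)/T_n$ bounded. It acts on $\cC$ by isometries. The action is transitive because $M$ is compact. For $g\in G$ we put $|g|=d_\omega(o,go)$.

Since $\Gamma$ is quasi-isometric to $X$, every asymptotic cone of $\Gamma$ is bi-Lipschitz homeomorphic to a cone of this form.

\subsection{A lower bound for the growth}
Set
\[
N(R)=\#\{h\in\Gamma: d(o,ho)\leq R\}\geq1 .
\]
Every ball of radius $R$ centered on the orbit $\Gamma o$ contains exactly $N(R)$ points of that orbit. The next lemma says that $N$ grows faster than linearly at the scales seen by $\cC$. It is here that we use $\dim M\geq2$.

\begin{lem}\label{lemgrowth}
There is $\rho>0$ such that for each $\e\in(0,\rho]$,
\[
N(\e T_n)\geq27\,N(\e T_n/21)\quad\text{for $\omega$-almost every } n .
\]
\end{lem}

\begin{proof}
Take a complete geodesic $c$ of $X$ with $c(0)=o$. It defines an isometrically embedded line $L:\R\to\cC$ by $L(t)=(c(tT_n))$.

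The sphere of radius $T_n$ about $o$ is the image of a Euclidean sphere under $\exp_o$, so it is connected. On it the function $d(\cdot,c(T_n))$ takes the values $0$ and $2T_n$. Hence it takes the value $T_n$ at some point $z_n$. The point $z=(z_n)$ is at distance $1$ from both $L(0)$ and $L(1)$, so it does not lie on $L$.

Let $L(t_0)$ be a point of $L$ closest to $z$, and let $\rho=d_\omega(z,L(t_0))>0$. Let $\sigma:[0,\rho]\to\cC$ be a geodesic from $L(t_0)$ to $z$. The distance from $\sigma(t)$ to $L$ is exactly $t$. For $\e\in(0,\rho]$ consider the $27$ points
\[
L(t_0+j\e/10),\qquad L(t_0-j\e/10),\qquad \sigma(j\e/10),\qquad j=1,\dots,9 .
\]
Their mutual distances are at least $\e/10>2\e/21$. Their distances to $L(t_0)$ are at most $9\e/10<20\e/21$.

Represent these points, and $L(t_0)$, by sequences in $\Gamma o$. For $\omega$-almost every $n$ we obtain $27$ disjoint balls of radius $\e T_n/21$ inside one ball of radius $\e T_n$, all centered on $\Gamma o$. Counting orbit points proves the lemma.
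\end{proof}

\subsection{There is no preferred branch}
From now on we assume that $\cC$ has a cut point. Since $G$ is transitive, $o$ is a cut point. We call the connected components of $\cC\setminus\{o\}$ \textit{branches}. They are open, and there are at least two of them. If $x$ and $y$ belong to different branches, a geodesic between them passes through $o$, and so
\begin{equation}\label{eqcut}
d_\omega(x,y)=d_\omega(x,o)+d_\omega(o,y).
\end{equation}

A group acting transitively on a tree may fix an end, and this singles out one branch at every point. We need to know that nothing similar happens for $G$.

\begin{prop}\label{propbranch}
For every branch $A$ there is $g\in G$ such that neither $go$ nor $g^{-1}o$ belongs to $A\cup\{o\}$.
\end{prop}

\begin{proof}
Suppose the contrary. Then for every $k\in G$ with $ko\neq o$, at least one of the points $ko$, $k^{-1}o$ belongs to $A$. Let $W=\cC\setminus(A\cup\{o\})$, which is open and nonempty.

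\begin{claim}\label{claimline}
If $g,h\in G$ and $go,ho\in W$, then $d_\omega(g^{-1}o,h^{-1}o)=\big||g|-|h|\big|$.
\end{claim}

To see this, put $k=gh^{-1}$. Then
\[
d_\omega(g^{-1}o,h^{-1}o)=|k|\quad\text{and}\quad |g|=d_\omega(k^{-1}o,ho).
\]
If $ko=o$, we get $|k|=0$ and $|g|=|h|$, as required. Otherwise we may assume that $k^{-1}o\in A$, since exchanging $g$ and $h$ replaces $k$ by $k^{-1}$. As $ho\in W$, equation \eqref{eqcut} gives $|g|=|k|+|h|$. This proves the claim.

Thus inversion squeezes a whole ball into a segment. We show that this is incompatible with Lemma \ref{lemgrowth}, because inversion is a bijection of $\Gamma$.

Choose $a=(a_n)\in G$ with $ao\in W$. Choose $\e\in(0,\rho]$ so that the closed ball of radius $\e$ about $ao$ lies in $W$. Let
\[
S_n=\{h\in\Gamma: d(ho,a_no)\leq\e T_n\},\qquad \#S_n=N(\e T_n),
\]
and
\[
\Delta_n=\max_{g,h\in S_n}\Big(d(g^{-1}o,h^{-1}o)-\big|d(o,go)-d(o,ho)\big|\Big).
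\]
Any sequence whose $n$-th term lies in $S_n$ is an element of $G$ that sends $o$ into $W$. Applying Claim \ref{claimline} to the sequences that realize the maximum, we get $\lim_\omega\Delta_n/T_n=0$.

Fix an integer $l$ with $27^l>4\cdot21^l$, and put $r=21^{-l}\e$. The numbers $d(o,ho)$, for $h\in S_n$, lie in an interval of length $2\e T_n$. Divide it into $4\cdot21^l$ intervals of length $rT_n/2$. This divides $S_n$ into at most $4\cdot 21^l$ classes.

For $\omega$-almost every $n$ we have $\Delta_n\leq rT_n/2$. For such $n$, any two elements $g,h$ of one class satisfy $d(g^{-1}o,h^{-1}o)\leq rT_n$. Hence each class has at most $N(rT_n)$ elements, and
\[
N(\e T_n)\leq4\cdot21^l\,N(rT_n).
\]
On the other hand, $l$ applications of Lemma \ref{lemgrowth} give $N(\e T_n)\geq27^l\,N(rT_n)$ for $\omega$-almost every $n$. This contradicts the choice of $l$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{secA}

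Since $\Gamma$ is not wide, we can choose $\omega$ and $(T_n)$ so that $\cC$ has a cut point. By Theorem \ref{criterion}, it suffices to show that $\lim_\omega\kappa(T_n)/T_n=0$.

Choose geodesic segments $\alpha_n,\beta_n$ of length $T_n$ with
\begin{equation}\label{eqworst}
\inf_{h\in\Gamma}\ex(\alpha_n,h\beta_n)\geq\kappa(T_n)-1 .
\end{equation}
The left-hand side does not change if either segment is translated by an element of $\Gamma$. So we may assume that $\alpha_n(T_n)$ and $\beta_n(0)$ stay at bounded distance from $o$. The points
\[
p=(\alpha_n(0))\quad\text{and}\quad q=(\beta_n(T_n))
\]
of $\cC$ are then at distance $1$ from $o$.

\begin{claim}\label{claimconcat}
There is $g\in G$ with $d_\omega(p,gq)=2+|g|$.
\end{claim}

\begin{proof}
If $p$ and $q$ lie in different branches, the identity works by \eqref{eqcut}.

Suppose that both lie in a branch $A$, and take $g$ from Proposition \ref{propbranch}. Since $go\notin A\cup\{o\}$, equation \eqref{eqcut} gives $d_\omega(p,go)=1+|g|$.

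A geodesic from $p$ to $o$ is contained in $A\cup\{o\}$, so it avoids $go$. Its image under $g^{-1}$ joins $g^{-1}p$ to $g^{-1}o$ and avoids $o$. Hence $g^{-1}p$ lies in the branch of $g^{-1}o$, which is not $A$. Using \eqref{eqcut} again,
\[
d_\omega(p,gq)=d_\omega(g^{-1}p,q)=d_\omega(g^{-1}p,o)+1=d_\omega(p,go)+1=2+|g| .\qedhere
\]
\end{proof}

For this element $g=(g_n)$ we have
\[
\lim_\omega\frac{\ex(\alpha_n,g_n\beta_n)}{T_n}=2+|g|-d_\omega(p,gq)=0 .
\]
Together with \eqref{eqworst}, this gives $\lim_\omega\kappa(T_n)/T_n=0$ and proves Theorem \ref{thmA}. \qed

\section{Proof of Theorem \ref{thmB}}\label{secthree}

\subsection{An obstruction to transitivity}
In this subsection $M$ has any dimension $\geq2$. For $h\in\Gamma\setminus\{1\}$ consider the displacement function $f_h(x)=d(x,hx)$, which is smooth and positive. By the first variation formula, $x$ is a critical point of $f_h$ if and only if it lies on an \textit{axis} of $h$, that is, on a geodesic translated by $h$. Geodesics are minimizing, so at a critical point we have $d(x,h^kx)=kf_h(x)$ for all $k\geq1$. It follows that $f_h$ has only one critical value,
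\begin{equation}\label{eqlength}
\ell(h)=\lim_{k\to\infty}\frac{d(o,h^ko)}{k}.
\end{equation}
A shortest closed curve in the free homotopy class of $h$ lifts to an axis. Hence $\ell(h)>0$ for every $h\neq1$.

\begin{prop}\label{propcenter}
If some element of $\Gamma\setminus\{1\}$ has finitely many conjugates, then the geodesic flow is not transitive.
\end{prop}

\begin{proof}
Let $h$ be such an element. Replacing it by a power, we may assume that $\ell=\ell(h)\geq1$. The function $f_h$ is invariant under the centralizer of $h$, which has finite index in $\Gamma$. So $f_h$ attains its maximum and its minimum, and both equal $\ell$. Thus $f_h$ is constant and every point lies on an axis of $h$. The same holds for all the conjugates $h_1,\dots,h_k$ of $h$.

Put $Z_i(x)=u(x,h_ix)$. Since $x$ lies on an axis of $h_i$, we also have $Z_i(x)=-u(x,h_i^{-1}x)$. The vectors $Z_i(x)$ form a $\Gamma$-invariant set. It projects to a compact set $F\subset SM$ that meets each fiber in finitely many points. Choose a nonempty open set $V\subset SM$ and $\delta\in(0,2]$ so that every vector of $V$ is at distance at least $\delta$ from the vectors of $F$ with the same foot point. Let $\eta=\eta(\delta)$ be given by Lemma \ref{lemcorner}, and let
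\[
U=\{v\in SM:\ d(\gamma_v(\ell),h_i\gamma_v(0))<\eta\ \text{ for some } i\}.
\]
The condition does not depend on the lift. The set $U$ is open and contains $F$.

Suppose that $v\in U$ and $\varphi_t(v)\in V$ for some $t\geq\ell$. Put $x=\gamma_v(0)$, $y=\gamma_v(t)$ and $z=\gamma_v(t+1)$, and take $i$ as in the definition of $U$. Then
\[
d(x,h_i^{-1}y)=d(h_ix,y)<\eta+t-\ell .
\]
Moreover $|u(y,h_i^{-1}y)+u(y,z)|=|\gamma_v'(t)-Z_i(y)|\geq\delta$, so Lemma \ref{lemcorner} gives
\[
d(h_i^{-1}y,z)\leq\ell+1-\eta .
\]
Adding the two inequalities we get $d(x,z)<t+1$, which is absurd. Thus no orbit goes from $U$ to $V$ in time at least $\ell$, and there is no dense forward orbit.
\end{proof}

\subsection{Dimension three}
Let $\dim M=3$. Then $X$ is diffeomorphic to $\R^3$, so every finite cover of $M$ is aspherical and irreducible. We use the following known results.
\begin{enumerate}
\item[(a)] In a closed aspherical Seifert manifold, the regular fiber generates an infinite cyclic normal subgroup of the fundamental group \cite{Sc}.
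\item[(b)] A closed orientable irreducible three-manifold is Seifert fibered, or its fundamental group is virtually polycyclic or acylindrically hyperbolic \cite{MO}.
\item[(c)] A closed orientable aspherical three-manifold with virtually solvable fundamental group is Seifert fibered or is finitely covered by a torus bundle over the circle with Anosov monodromy (see \cite{AFW}).
\item[(d)] The asymptotic cones of a finitely generated acylindrically hyperbolic group have cut points \cite{Si}.
\end{enumerate}

Suppose first that a finite cover of $M$ is Seifert fibered. By (a), some nontrivial element of $\Gamma$ has a centralizer of finite index, and hence finitely many conjugates. By Proposition \ref{propcenter} the flow is not transitive.

Suppose now that no finite cover of $M$ is Seifert fibered, and let $M'$ be an orientable cover of degree at most two. If $\pi_1(M')$ were virtually polycyclic, then by (c) the group $\Gamma$ would contain $\Z^2\rtimes_B\Z$ for a hyperbolic matrix $B$. In that group the $k$-th power of an element $h$ of $\Z^2$ has word length $O(\log k)$. By \eqref{eqlength} this would give $\ell(h)=0$ for some $h\neq1$, which is impossible.

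By (b), the group $\pi_1(M')$ is therefore acylindrically hyperbolic, and by (d) it is not wide. It has finite index in $\Gamma$, so $\Gamma$ is not wide either. Theorem \ref{thmA} shows that the flow is transitive. \qed

\section{Proof of Theorem \ref{thmC}}\label{secC}

We first show that a ball can look large from only boundedly many integer points of a geodesic aimed at its center.

\begin{lem}\label{lemcount}
For all $R>0$ and $\delta\in(0,2]$ there is $C=C(R,\delta)$ with the following property. For every geodesic $\gamma:\R\to X$, there are at most $C$ integers $k\geq R+1$ such that
\begin{equation}\label{eqbad}
\big|u(\gamma(-k),y)-\gamma'(-k)\big|\geq\delta\quad\text{for some } y\in B(\gamma(0),R).
\end{equation}
\end{lem}

\begin{proof}
For $k\geq0$ and $y\in X$ put
\[
e_k(y)=1+d(\gamma(-k),y)-d(\gamma(-k-1),y).
\]
Each $e_k$ is nonnegative and $2$-Lipschitz. For $y\in B(\gamma(0),R)$ and every $j\geq1$,
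\begin{equation}\label{eqsum}
\sum_{k=0}^{j-1}e_k(y)=j+d(\gamma(0),y)-d(\gamma(-j),y)\leq2R .
\end{equation}

Let $\eta=\eta(\delta)$ be given by Lemma \ref{lemcorner}. Since $M$ is compact, $B(\gamma(0),R)$ has an $\eta/4$-dense subset $Y$ with at most $C_0$ points, where $C_0$ depends only on $R$ and $\eta$.

Suppose that $k\geq R+1$ and $y$ satisfy \eqref{eqbad}. Lemma \ref{lemcorner}, applied to $\gamma(-k-1)$, $\gamma(-k)$ and $y$, gives $e_k(y)\geq\eta$. Hence $e_k(y')\geq\eta/2$ for some $y'\in Y$. By \eqref{eqsum}, a given $y'$ can serve for at most $4R/\eta$ values of $k$. The lemma holds with $C=4RC_0/\eta$.
\end{proof}

Fix $R$ and $\delta$. For an integer $k\geq R+1$, let $E_k$ be the closed set of those $v\in SM$ for which
\[
\big|u(\gamma_v(0),y)-\gamma_v'(0)\big|\geq\delta\quad\text{for some } y\in B(\gamma_v(k),R).
\]
Lemma \ref{lemcount} says that
\[
\sum_{k\geq R+1}\mathbf 1_{E_k}(\varphi_{-k}(v))\leq C\quad\text{for every } v\in SM .
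\]
Integrating against the invariant measure $\mu$ gives $\sum_k\mu(E_k)\leq C$. By the Borel--Cantelli lemma, $\mu$-almost every $v$ belongs to only finitely many $E_k$.

We apply this to all positive integers $R$ and to a sequence of values of $\delta$ tending to zero. Since $B(\gamma_v(t),R)\subset B(\gamma_v(\lfloor t\rfloor),R+1)$, we obtain the limit in Theorem \ref{thmC}.

Finally, let $v$ satisfy that limit for every $R$, and let $\sigma$ be a ray issuing from $\gamma_v(0)$. Suppose that the distance from $\gamma_v(t)$ to $\sigma$ does not tend to infinity. Then for some $R$ the ray $\sigma$ meets $B(\gamma_v(t),R)$ for arbitrarily large $t$. At a point $y$ of such an intersection we have $u(\gamma_v(0),y)=\sigma'(0)$. It follows that $\sigma'(0)=\gamma_v'(0)$, so the two rays coincide. \qed

\end{document}
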